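\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\pfbegin}{\noindent{\bf Proof:\ }}
\newcommand{\pfend}{\hspace*{\fill}$\Box$\par\bigskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diag}{\mathrm{diag}}

\title{Suslin's Theorem for $2\times 2$ Matrices:\\
Generation by Cubic Cohn Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Suslin, elementary matrices generate $SL_n(k[x_1,\ldots,x_m])$ for $n\geq 3$. For $n=2$ and $m\geq 2$, even the set of all unipotent matrices fails to generate. We show that a single polynomial formula supplies all the missing generators. If $k$ is a field of characteristic other than $2$ and $3$, then $SL_2(k[x_1,\ldots,x_m])$ is generated by the matrices
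$$\begin{pmatrix}1+fg&f^3\\ g^3&1-fg+f^2g^2\end{pmatrix},\qquad f,g\in k[x_1,\ldots,x_m].$$
A version with four parameters works over every field, over $\Z$, and for Laurent polynomials. Over any commutative ring the matrices with four parameters generate a normal subgroup of $SL_2$. The quotient is nilpotent for Noetherian rings of finite dimension and homotopy invariant for unramified regular rings. For a smooth affine variety it is the group of $\mathbb{A}^1$-homotopy classes of maps to the punctured plane.
\end{abstract}

\section{Introduction}

In 1977, A.~Suslin \cite{suslin} established a $K_1$-version of the Quillen--Suslin theorem. Over a field $k$ it reads as follows.
\begin{quote}
For $n\geq 3$, the group $SL_n(k[x_1,\ldots,x_m])$ coincides with its subgroup $E_n(k[x_1,\ldots,x_m])$ generated by the elementary matrices $E_{ij}(a)$.
\end{quote}
H.~Park and C.~Woodburn \cite{pw} turned this into an algorithm, and the theorem has been extended to reductive groups of isotropic rank at least two (see \cite{stavrova}). It is false for $n=2$, since P.~M.~Cohn \cite{cohn} showed that
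\begin{equation}\label{eq:cohn}
\begin{pmatrix}1+xy&x^2\\-y^2&1-xy\end{pmatrix}
\end{equation}
is not in $E_2(k[x,y])$. Yet $n=2$ is the case of two-channel filter banks in {\em Signal Processing}, where one wants to build an arbitrary multidimensional bank from blocks of a fixed kind \cite{thk}.

The known results for $n=2$ are mostly negative. Elementary matrices fail to generate over most Laurent polynomial rings \cite{bm,is}. Nor is it enough to adjoin all matrices of Cohn's type, which are unipotent. After work of F.~Grunewald, J.~Mennicke and L.~Vaserstein \cite{gmv}, S.~Krsti\'c and J.~McCool \cite{km} proved that if $R$ is a domain and not a field, then $SL_2(R[x])$ modulo all its unipotent elements has a free quotient of infinite rank. On the positive side, membership in $E_2(k[x_1,\ldots,x_m])$ can be decided \cite{thk}. Also, for $k$ algebraically closed of characteristic zero, the matrices in $SL_2(k[x,y])$ with an entry of degree at most two have been classified \cite{ckp}.

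Cohn's matrix comes from factoring a difference of two squares. We prove that the matrices which come from factoring a sum of two cubes generate the whole group. All rings in this paper are commutative.

\begin{definition}
A {\bf cubic Cohn matrix} over a ring $R$ is a matrix
$$K(x,y,s,t)=\begin{pmatrix}1+\mu&st^2x^3\\ s^2ty^3&1-\mu+\mu^2\end{pmatrix},\qquad \mu=stxy,$$
with $x,y,s,t\in R$. Its determinant is $1$. We denote by $P(R)$ the set of finite products of cubic Cohn matrices over $R$.
\end{definition}

\begin{thm}\label{thm:main}
Let $D$ be a Euclidean domain, for instance a field or $\Z$, and let $R=D[x_1,\ldots,x_m,y_1^{\pm1},\ldots,y_l^{\pm1}]$ with $m,l\geq0$. Then
$$SL_2(R)=P(R).$$
If $6$ is invertible in $D$, every element of $SL_2(R)$ is a product of matrices $K(f,g,1,1)$ with $f,g\in R$.
\end{thm}

\begin{remark}
Over a field the number two of parameters is the least possible, because $SL_2(k[x])=E_2(k[x])$. The matrices $K(f,g,1,1)$ themselves are not new: special ones serve in \cite{km} to exhibit the free quotient, and they occur in the list of \cite{ckp}. The assertion of Theorem~\ref{thm:main} is that nothing else is needed.
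\end{remark}

The proof shows that $P(R)$ has the main properties which $E_n(R)$ has for $n\geq3$ and which $E_2(R)$ lacks.
\begin{itemize}
\item In section 2, we write a cubic Cohn matrix as a difference quotient of unipotent matrices. This gives the normality of $P(R)$ in $GL_2(R)$ and a Mennicke relation modulo $P(R)$.
\item In section 3, we show that difference quotients of cubic Cohn matrices lie in $P(R)$ again. The {\em Quillen Induction Process} therefore applies to $P(R)$.
\item In section 4, the equality $SL_2(R)=P(R)$ is reduced to the case of a matrix with a monic entry over a polynomial ring with local coefficient ring.
\item In section 5, we factor such matrices, adapting the algorithm of M.~P.~Murthy for $SL_3$.
\item In section 6, we remove the parameters $s$ and $t$, and summarize the resulting algorithm over a field.
\item In section 7, we prove for $SL_2(R)/P(R)$ the analogues of the homotopy invariance theorem of T.~Vorst \cite{vorst} and of the nilpotence theorem of A.~Bak \cite{bak}.
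\end{itemize}

\section{Normality of $P(R)$ in $GL_2(R)$}

Let $R$ be any ring. We use the following facts without comment. Two matrices in $SL_2(R)$ with the same first row differ by a left factor $E_{21}(c)$, and two with the same first column differ by a right factor $E_{12}(c)$. A matrix in $SL_2(R)$ with an invertible entry lies in $E_2(R)$; in particular $SL_2(R)=E_2(R)$ for local $R$. A ring homomorphism $R\to R'$ maps $P(R)$ into $P(R')$, and onto it if the homomorphism is surjective.

Put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\in E_2(R).$$
We have $K(1,0,s,1)=E_{12}(s)$, $K(0,1,1,t)=E_{21}(t)$ and $K(x,y,s,t)^T=K(y,x,t,s)$. Moreover $A^{-1}=JA^TJ^{-1}$ for $A\in SL_2(R)$. Hence $P(R)$ is a group, contains $E_2(R)$, and is stable under transposition.

For a column $v=(v_1,v_2)^T$, set
$$v^\perp=(v_2,-v_1),\qquad U(v,\tau)=I+\tau\,vv^\perp .$$
The $U(v,\tau)$ are the Cohn-type matrices of \cite{pw}, and (\ref{eq:cohn}) is one of them. If $e_1,e_2$ is the standard basis, then $U(e_2,\tau)=E_{21}(\tau)$. For $G\in GL_2(R)$ we have $GU(v,\tau)G^{-1}=U(Gv,\tau/\det G)$.

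\begin{definition}
For columns $v,w$ and scalars $z,t$, put $v'=v+z^2w$ and
\begin{align}
\Delta(v,w,z,t)&=U(v',t/z)\,U(v,-t/z)\nonumber\\
&=I+tz\,(wv^\perp+v'w^\perp)-t^2(w^\perp v)\,v'v^\perp.\label{eq:delta}
\end{align}
\end{definition}

The second expression is obtained by multiplying out. It has no denominator, so it defines $\Delta$ over any ring. The following identities are clear from the first expression when the arguments are indeterminates, and therefore hold in general:
\begin{align}
G\,\Delta(v,w,z,t)\,G^{-1}&=\Delta(Gv,Gw,z,t/\det G),\label{eq:equiv}\\
\Delta(v,w+w',z,t)&=\Delta(v+z^2w,w',z,t)\,\Delta(v,w,z,t).\label{eq:cocycle}
\end{align}
Substituting in (\ref{eq:delta}), we find that the first row of $\Delta((x,q)^T,se_2,z,t)$ is
\begin{equation}\label{eq:row}
\bigl(\,1+stx(z-txq),\ \ st^2x^3\,\bigr),
\end{equation}
which is the first row of $K(x,z-txq,s,t)$. For $q=0$ the second rows agree as well:
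\begin{equation}\label{eq:K}
K(x,y,s,t)=\Delta(xe_1,se_2,y,t).
\end{equation}

\begin{thm}\label{thm:normal}
All the matrices $\Delta(v,w,z,t)$ and $U(v,t)$ over $R$ lie in $P(R)$, and $P(R)$ is normal in $GL_2(R)$.
\end{thm}
\pfbegin
If $w\in Re_2$, then $\Delta(v,w,z,t)\in P(R)$ by (\ref{eq:row}). Conjugation by $J$ gives the case $w\in Re_1$, and (\ref{eq:cocycle}) gives the general case. Also $U(v,t)=\Delta(0,v,1,t)$. By (\ref{eq:K}) the matrices $\Delta$ generate $P(R)$, and by (\ref{eq:equiv}) they are permuted by conjugation.
\pfend

For a unimodular row $(a,b)$ over $R$, let $[a,b]\in SL_2(R)/P(R)$ be the class of any matrix with first row $(a,b)$. It is unchanged by elementary column operations. Using $J$, $-I$ and conjugation by $\diag(1,-1)$, we see that $[a,b]=1$ if and only if $[b,a]=1$.

Suppose that $z\in R$ is not a zero divisor. Let $\Gamma(z)$ be the group of matrices in $SL_2(R)$ congruent to $I$ modulo $z$. Let $\theta$ be conjugation by $\diag(z,1)$ on $SL_2(R_z)$:
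$$\theta\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}a&zb\\c/z&d\end{pmatrix}.$$
Both $\theta$ and $\theta^{-1}$ map $\Gamma(z)$ into $SL_2(R)$.

\begin{lemma}\label{lem:twist}
For $B\in\Gamma(z)$ and $G\in E_2(R)$, we have $\theta(GBG^{-1})\equiv\theta(B)$ modulo $P(R)$.
\end{lemma}
\pfbegin
Since $\Gamma(z)$ is normal, we may assume that $G$ is an elementary matrix. If $G=E_{12}(t)$, then $\theta(G)=E_{12}(zt)\in P(R)$ and the claim follows from Theorem~\ref{thm:normal}.

Let $G=E_{21}(t)$, so that $\theta(G)=U(e_2,t/z)$. The second column of $\theta(B)$ is $z^2\beta e_1+de_2$, with $\beta\in R$ and $d\equiv1\pmod z$. Hence
\begin{align*}
\theta(B)\,\theta(GBG^{-1})^{-1}&=U(de_2+z^2\beta e_1,\,t/z)\;U(e_2,-t/z)\\
&=\Delta(de_2,\beta e_1,z,t)\;E_{21}\bigl(t(d^2-1)/z\bigr),
\end{align*}
and both factors are in $P(R)$.
\pfend

The next relation has the form of the one satisfied by symplectic Mennicke symbols \cite{bms}. Its second part is known modulo certain polynomial families of matrices, from the work of Vaserstein \cite{vaserstein} and of M.~Larsen and D.~Q.~N.~Nguyen \cite[Proposition 1.3]{ln}. The idea of comparing $\theta$ with $\theta^{-1}$ is taken from there.

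\begin{lemma}\label{lem:square}
Let $a,b,z$ be elements of a ring $R$ such that $(a,bz^2)$ is unimodular. Then $[a,bz^2]=[a,b][a,z^2]$. If $a\equiv1\pmod z$, then $[a,bz^2]=[a,b]$.
\end{lemma}
\pfbegin
For the first assertion we may take $R=\Z[a,b,c,d,z]/(ad-bcz^2-1)$, in which $z$ is not a zero divisor. For $B\in\Gamma(z)$ we have $\theta(JBJ^{-1})=J\theta^{-1}(B)J^{-1}$. So $\theta(B)\equiv\theta^{-1}(B)$ modulo $P(R)$ by Lemma~\ref{lem:twist}. Apply this to
$$B=\begin{pmatrix}a&zb\\zc&d\end{pmatrix}\begin{pmatrix}a&z\\zbc&d\end{pmatrix}^{-1}.$$
We get $[a,bz^2][a,z^2]^{-1}=[a,b][a,1]^{-1}=[a,b]$.

If $a\equiv1\pmod z$, then $(a,z^2)$ is the first row of a matrix (\ref{eq:cohn}), so $[a,z^2]=1$ by Theorem~\ref{thm:normal}.
\pfend

\begin{cor}\label{cor:monomial}
Let $A\in SL_2(R)$, $z_1,\ldots,z_r\in R$ and $n_1,\ldots,n_r\geq0$. Suppose that some off-diagonal entry of $A$ equals $\pm z_1^{n_1}\cdots z_r^{n_r}$, and that some diagonal entry is congruent to $1$ modulo $z_1\cdots z_r$. Then $A\in P(R)$.
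\end{cor}
\pfbegin
After transposing and conjugating by $J$ if necessary, the two entries form the first row $(a,b)$. By Lemma~\ref{lem:square} we may replace each $n_i$ by $0$ or $1$ without changing $[a,b]$. Then $b$ divides $a-1$, and one column operation makes $a=1$.
\pfend

\section{Glueing of Local Factorizations}

In Suslin's proof, denominators are cleared by means of the identity $E_{ij}(a+\delta)=E_{ij}(\delta)E_{ij}(a)$. The following computation takes its place.

\begin{lemma}\label{lem:diff}
Let $u=(x,y,s,t)$, and let $u'$ be obtained by adding $\delta$ to one coordinate of $u$. Let $\mu$ and $\mu'$ be the products of the coordinates of $u$ and of $u'$. Put $\nu=1-\mu+\mu^2$ and $\rho=\mu+\mu'-1$. According to the coordinate that is changed, the following holds.
\begin{itemize}
\item[$(x)$] The second row of $K(u')K(u)^{-1}$ is $\bigl(-\delta\rho s^3t^2y^4,\ 1+\delta\rho sty(1+\mu)\bigr)$.
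\item[$(y)$] The first row of $K(u')K(u)^{-1}$ is $\bigl(1+\delta stx\nu,\ -\delta s^2t^3x^4\bigr)$.
\item[$(s)$] The first row of $K(u')K(u)^{-1}$ is $\bigl(1+\delta txy(1-\mu),\ \delta t^2x^3\bigr)$.
\item[$(t)$] The first column of $K(u)^{-1}K(u')$ is $\bigl(1+\delta sxy(1-\mu),\ \delta s^2y^3\bigr)^T$.
\end{itemize}
\end{lemma}
\pfbegin
Write $b=st^2x^3$ and $c=s^2ty^3$, and use primes for the values at $u'$. Then
$$K(u)^{-1}=\begin{pmatrix}\nu&-b\\-c&1+\mu\end{pmatrix},\qquad (1+\mu)\nu-bc=1.$$
In case $(x)$, $c'=c$, so the second row is $\bigl(-c(\nu'-\nu),\,1+(\nu'-\nu)(1+\mu)\bigr)$, and $\nu'-\nu=\delta\rho sty$. In case $(y)$, $b'=b$, so the first row is $\bigl(1+(\mu'-\mu)\nu,\,-b(\mu'-\mu)\bigr)$. In case $(s)$, $b'\mu=b\mu'$, so the first row is $\bigl(1+(\mu'-\mu)\nu-(b'-b)c,\ b'-b\bigr)$, and $(b'-b)c=(\mu'-\mu)\mu^2$. Case $(t)$ is the transpose of case $(s)$.
\pfend

In all four cases, a diagonal entry and an off-diagonal entry have the shape
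\begin{equation}\label{eq:shape}
1+\delta\,z_1\cdots z_r\,g\qquad\mbox{and}\qquad\pm\,\delta\,z_1^{n_1}\cdots z_r^{n_r},\qquad n_1+\cdots+n_r>r,
\end{equation}
where $g$ and the $z_i$ are polynomials in $u$ and $\delta$ with integer coefficients. The row (\ref{eq:row}) has this shape too, with $\delta=s$.

Let $h\in R$ be a non-zero-divisor. We make $R_h$ a topological ring by taking the sets $h^NR$ as a basis of neighborhoods of $0$. Then $SL_2(R)$ is an open subgroup of $SL_2(R_h)$. For a list ${\bf u}=(u_1,\ldots,u_n)$ of quadruples, write
$$W({\bf u})=K(u_1)\cdots K(u_n).$$
If $G_i=K(u_1)\cdots K(u_{i-1})$, then
\begin{equation}\label{eq:telescope}
W({\bf u}')W({\bf u})^{-1}=\prod_{i=1}^nG_i\,K(u_i')K(u_i)^{-1}\,G_i^{-1}.
\end{equation}

\begin{lemma}\label{lem:cont}
With this notation, the following statements hold.
\begin{enumerate}
\item Let $G\in P(R_h)$. Then $GBG^{-1}B^{-1}\in P(R)$ for all $B\in SL_2(R)$ close enough to $I$.
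\item Let ${\bf u}\in R_h^{4n}$. Then $W({\bf u}')W({\bf u})^{-1}\in P(R)$ for all ${\bf u}'\in R_h^{4n}$ close enough to ${\bf u}$.
\end{enumerate}
\end{lemma}
\pfbegin
{\em Step 1.} Suppose that $A\in SL_2(R)$ has two entries of the shape (\ref{eq:shape}), where $z_i,g\in h^{-j}R$ and $\delta\in h^{jL}R$, with $L=n_1+\cdots+n_r$. We claim that $A\in P(R)$. Put $\zeta_i=h^jz_i\in R$ and $\delta_0=h^{-jL}\delta\in R$. The two entries become
$$1+\delta_0\zeta_1\cdots\zeta_r\cdot h^{j(L-r)}g\qquad\mbox{and}\qquad\pm\,\delta_0\zeta_1^{n_1}\cdots\zeta_r^{n_r}.$$
Since $L>r$, we have $h^{j(L-r)}g\in R$, and Corollary~\ref{cor:monomial} applies.

\medskip\noindent
{\em Step 2.} Fix $u=(x,y,s,t)\in R_h^4$. If $u'$ is close enough to $u$ and has the same last coordinate, then $K(u')K(u)^{-1}\in P(R)$. To see this, change $x$, $y$ and $s$ one at a time. Each of the three quotients tends to $I$ as $u'\to u$, so it eventually lies in $SL_2(R)$. By Lemma~\ref{lem:diff} it has entries of the shape (\ref{eq:shape}), in which $\delta\to0$ while the denominators of $g$ and the $z_i$ stay bounded. So Step 1 applies.

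\medskip\noindent
{\em Step 3.} We prove (1). Conjugation is continuous, so it suffices to treat $G=K(u)$ with $u=(x,y,s,t)$. Write $v=xBe_1=(x',q)^T$ and $sBe_2=(\delta,s')^T$. As $B\to I$ we have $(x',q,\delta,s')\to(x,0,0,s)$. By (\ref{eq:K}), (\ref{eq:equiv}) and (\ref{eq:cocycle}),
$$BK(u)B^{-1}=\Delta(v+y^2s'e_2,\,\delta e_1,\,y,\,t)\cdot\Delta(v,\,s'e_2,\,y,\,t).$$
The first factor tends to $I$. Its conjugate by $J^{-1}$ has second argument $\delta e_2$, so by (\ref{eq:row}) and Step 1 it eventually lies in $P(R)$. By (\ref{eq:row}) again, the second factor equals $E_{21}(\varepsilon)K(u')$, where $u'=(x',\,y-tx'q,\,s',\,t)$. This factor and $K(u')$ both tend to $K(u)$, so eventually $\varepsilon\in R$. Step 2 now gives $BK(u)B^{-1}K(u)^{-1}\in P(R)$, and (1) follows by taking inverses.

\medskip\noindent
{\em Step 4.} We prove (2). By (\ref{eq:telescope}) and (1) we may assume $n=1$. Change the coordinate $t$ first, obtaining $u''$. By Lemma~\ref{lem:diff} and Step 1, the matrix $K(u)^{-1}K(u'')$ is in $P(R)$ and close to $I$. By (1), its conjugate $K(u'')K(u)^{-1}$ is in $P(R)$. Now change $x,y,s$ as in Step 2. The argument there is uniform for $u''$ near $u$, since it uses only a bound on the denominators.
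\pfend

With Lemma~\ref{lem:cont} in hand, the patching arguments of Quillen \cite{quillen} and Suslin \cite{suslin} go through.

\begin{thm}\label{thm:glue}
(Quillen Induction) Let $R$ be a domain and $A\in SL_2(R[X])$. If $A\in P(R_M[X])$ for every maximal ideal $M$ of $R$, then $A(X)A(0)^{-1}\in P(R[X])$.
\end{thm}
\pfbegin
Let $\mathfrak a$ be the set of $r\in R$ such that $A(X+rY)A(X)^{-1}\in P(R[X,Y])$. The substitutions $Y\mapsto cY$ and $X\mapsto X+r'Y$ show that $\mathfrak a$ is an ideal.

Given $M$, write $A=W({\bf u}(X))$ with ${\bf u}(X)\in R_h[X]^{4n}$ for some $h\notin M$. In $R[X,Y]_h$, the tuple ${\bf u}(X+h^NY)$ tends to ${\bf u}(X)$ as $N\to\infty$. By Lemma~\ref{lem:cont}(2), $h^N\in\mathfrak a$ for large $N$. Thus $\mathfrak a$ lies in no maximal ideal, and $1\in\mathfrak a$. Setting $X=0$ gives the assertion.
\pfend

\begin{lemma}\label{lem:patch}
Let $R'\subseteq R$ be domains, and let $0\neq h\in R'$ be such that $R'/hR'\to R/hR$ is an isomorphism. Then
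$$SL_2(R)\cap P(R_h)\subseteq P(R)\cdot SL_2(R').$$
\end{lemma}
\pfbegin
The hypothesis gives $R=R'+h^NR$ and $R'\cap h^NR=h^NR'$ for all $N$. So $R'_h$ is dense in $R_h$, and $R\cap R'_h=R'$.

Let $A=W({\bf u})\in SL_2(R)$ with ${\bf u}$ over $R_h$, and choose ${\bf u}'$ over $R'_h$ close to ${\bf u}$. By Lemma~\ref{lem:cont}(2), $W({\bf u}')\in P(R)A$. The entries of $W({\bf u}')$ therefore lie in $R\cap R'_h=R'$.
\pfend

\section{Reduction to a Monic Entry}

The proof of the following theorem is postponed to section 5.

\begin{thm}\label{thm:local}
Let $R$ be a local ring. Every matrix in $SL_2(R[X])$ with a monic entry lies in $P(R[X])$.
\end{thm}

We first deduce an analogue of Horrocks' theorem.

\begin{cor}\label{cor:monic}
(Monic Inversion) Let $R$ be a domain and $f\in R[X]$ a monic polynomial. If $A\in SL_2(R[X])$ lies in $P(R[X]_f)$, then $A\in P(R[X])\cdot SL_2(R)$.
\end{cor}
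\pfbegin
Write $A=W({\bf u})$ with ${\bf u}\in (R[X]_f)^{4n}$. Let ${\bf u}'$ be obtained by adding $f^NX^j$ to every coordinate. By Lemma~\ref{lem:cont}(2) we can fix $N$ so that $A'=W({\bf u}')$ lies in $P(R[X])A$ for all $j\geq0$.

Embed $R[X]_f$ in $R((X^{-1}))$, and put $L=N\deg f+j$. For large $j$, every coordinate of ${\bf u}'$ has leading term $X^L$. The entries of $K$ have total degrees $4,6,6,8$ in the parameters. So the $(2,2)$ entry of $W$ has degree $8n$, and its only term of that degree is the square of the product of all the parameters. The $(2,2)$ entry of $A'$ is therefore monic of degree $8nL$. By Theorems~\ref{thm:local} and \ref{thm:glue}, $A'\in P(R[X])\,A'(0)$.
\pfend

Call a domain $D$ {\em quasi-Euclidean} if every row $(a,b)\in D^2$ can be brought to the form $(c,0)$ by elementary column operations. Euclidean domains have this property, and it implies $SL_2(D)=E_2(D)$. Let $D\langle X\rangle$ be the localization of $D[X]$ at all monic polynomials. The next lemma is of a standard kind (compare \cite{lam}).

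\begin{lemma}\label{lem:euclid}
If $D$ is a Noetherian quasi-Euclidean domain, then so is $D\langle X\rangle$.
\end{lemma}
\pfbegin
Let $Y=X^{-1}$, and let $S$ be the localization of $D[Y]$ at $1+YD[Y]$. Then $D\langle X\rangle=S_Y$ and $S/YS=D$, and $Y$ is in the Jacobson radical of $S$. Invertible diagonal matrices normalize $E_2(S_Y)$, so in reducing a row we may multiply either entry by a power of $Y$.

Start with $(a,b)\in S^2$. Elementary operations lifted from $D$ make $b=Yb_1$ with $b_1\in S$. If $b_1\in aS+bS$, then $b_1(1-Yc)\in aS$ for some $c\in S$; hence $a$ divides $b$, and we are done. Otherwise replace $(a,b)$ by $(a,b_1)$, which generates a strictly larger ideal of $S$. Since $S$ is Noetherian, the process stops.
\pfend

\noindent{\bf Proof of the first assertion of Theorem~\ref{thm:main}:}
We prove $SL_2(R)=P(R)$ for all Noetherian quasi-Euclidean domains $D$, by induction on $m+l$. The case $m+l=0$ is clear.

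Single out one variable $X$, so that $R=R_0[X]$ or $R=R_0[X^{\pm1}]$, and let $A\in SL_2(R)$. Inverting all the monic polynomials of $D[X]$ turns $R$ into a ring of the same kind over $D\langle X\rangle$, with one variable fewer. By Lemma~\ref{lem:euclid} and induction, $A\in P(R_f)$ for some monic $f\in D[X]$.

If $R=R_0[X]$, Corollary~\ref{cor:monic} gives $A\in P(R)\,SL_2(R_0)$, and $SL_2(R_0)=P(R_0)$ by induction.

If $R=R_0[X^{\pm1}]$, put $Y=X^{-1}$, $R'=R_0[Y]$ and $h=Y^{\deg f}f\in1+YD[Y]$. Then $R_f=R_h$. Also $R'/hR'\cong R/hR$, since $Y$ is invertible modulo $h$. By Lemma~\ref{lem:patch}, $A\in P(R)\,SL_2(R')$, and $SL_2(R')=P(R')$ by the preceding case.
\pfend

\section{Factorization over $R[X]$ for a Local Ring $R$}

Throughout this section $R$ is local. Murthy's algorithm for $SL_3$ (\cite{murthy}, reproduced in \cite[section 5]{pw}) removes a factor $X$ from one entry of a row, using the multiplicativity of Mennicke symbols. Lemma~\ref{lem:square} only removes a factor $X^2$. The following lemma closes the gap.

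\begin{lemma}\label{lem:X}
Let $(a,b)$ be a unimodular row over $R[X]$ with $a(0)$ a unit. If $[a,b]=1$, then $[a,Xb]=1$.
\end{lemma}
\pfbegin
We use $\Gamma(z)$ and $\theta$ from section 2, for the ring $R[X]$ and $z=X$.

\medskip\noindent{\bf Claim:} If $A\in P(R[X])$ and $A(0)=I$, then $\theta(A)\in P(R[X])$.

\medskip
Let $\Gamma'$ be the group of those $B\in\Gamma(X)$ for which $\theta(B)\in P(R[X])$. By Lemma~\ref{lem:twist}, it is normalized by $E_2(R)=SL_2(R)$. Write $A=W({\bf u}(X))$. Then $W({\bf u}(0))=I$. By (\ref{eq:telescope}), it is enough to show that $K(u(X))K(u(0))^{-1}\in\Gamma'$ for a single quadruple $u(X)$.

Pass from $u(0)$ to $u(X)$ one coordinate at a time, beginning with $t$. At each step the increment is $\delta=X\delta_0$ with $\delta_0\in R[X]$. The matrix $B$ considered in Lemma~\ref{lem:diff} thus lies in $\Gamma(X)$. By (\ref{eq:shape}), $\theta(B)$ has a diagonal entry congruent to $1$ modulo $X\delta_0z_1\cdots z_r$, and an off-diagonal entry
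$$\pm X^i\delta_0z_1^{n_1}\cdots z_r^{n_r},\qquad i\in\{0,2\}.$$
So $B\in\Gamma'$ by Corollary~\ref{cor:monomial}. In the first step the quotient that we need is $K(u(0))BK(u(0))^{-1}$, which is in $\Gamma'$ because $K(u(0))\in SL_2(R)$. In the other three steps it is $B$ itself. This proves the claim.

\medskip
Now let $[a,b]=1$. Multiplying on the right by $\diag(a(0)^{-1},a(0))\in E_2(R)$, we may assume $a(0)=1$. By Lemma~\ref{lem:square}, $[a,X^2b]=1$. Choose $A\in P(R[X])$ with first row $(a,X^2b)$. After a constant row operation, $A(0)=I$. The first row of $\theta(A)$ is $(a,X^3b)$. The claim and Lemma~\ref{lem:square} give $[a,Xb]=[a,X^3b]=1$.
\pfend

The rest of the argument follows Murthy's.

\medskip\noindent{\bf Proof of Theorem~\ref{thm:local}:}
Multiplying by powers of $J$ on both sides, we can move the monic entry to position $(1,1)$. So we must show that $[f,g]=1$ for every unimodular row with $f$ monic. We use induction on $d=\deg f$, the case $d=0$ being clear. Let $d>0$. Dividing $g$ by $f$, we may assume $\deg g<d$.

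\medskip\noindent Case 1: $g(0)$ is a unit.\\
Subtracting a constant multiple of $g$ from $f$, we may assume $f=Xf_1$, with $f_1$ monic of degree $d-1$. The row $(f_1,g)$ is unimodular, and $[f_1,g]=1$ by induction. Hence $[g,f_1]=1$. By Lemma~\ref{lem:X}, $[g,f]=1$, and so $[f,g]=1$.

\medskip\noindent Case 2: $g(0)$ is not a unit.\\
Complete $(f,g)$ by a second row $(g',f')$ with $ff'-gg'=1$. Subtracting a multiple of the first row, we arrange $\deg g'<d$. Since $f$ is monic, this forces $\deg f'<d$. The element $f(0)f'(0)=1+g(0)g'(0)$ is a unit, so $g(0)+f'(0)$ is a unit. Adding the second row to the first gives $[f,g]=[f+g',\,g+f']$, and this row falls under Case 1.
\pfend

\section{Eliminating Two Parameters}

The identity $6a=(a+1)^3+(a-1)^3+(-a)^3+(-a)^3$ shows that the next theorem contains the second assertion of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:two}
Suppose that every element of the ring $R$ is a sum of cubes. Then every element of $P(R)$ is a product of matrices $K(f,g,1,1)$ with $f,g\in R$.
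\end{thm}
\pfbegin
Let $H$ be the set of such products. It contains $K(f,0,1,1)=E_{12}(f^3)$ and $K(0,g,1,1)=E_{21}(g^3)$, hence all of $E_2(R)$. Call a pair $(s,t)$ {\em good} if $K(x,y,s,t)\in H$ for all $x,y\in R$. Pairs of cubes are good, since
$$K(x,y,\sigma^3,\tau^3)=K(\sigma\tau^2x,\,\sigma^2\tau y,\,1,\,1).$$
Cases $(s)$ and $(t)$ of Lemma~\ref{lem:diff} show that
\begin{align*}
K(x,y,s+\delta,t)&\in E_2(R)\;K(x,\,y(1-\mu),\,\delta,\,t)\;K(x,y,s,t),\\
K(x,y,s,t+\delta)&\in K(x,y,s,t)\;K(x(1-\mu),\,y,\,s,\,\delta)\;E_2(R).
\end{align*}
So the good pairs are closed under addition in either coordinate, the other being fixed. Hence all pairs are good.
\pfend

\begin{remark}
Let $k$ be a field in which one can compute and factor polynomials. For $A\in SL_2(k[x_1,\ldots,x_m])$, the proofs give an algorithm on the plan of \cite{pw}.
\begin{enumerate}
\item By a change of variables and a constant diagonal factor, make one entry monic in $X=x_m$.
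\item Factor $A$ as in section 5, at successive maximal ideals of $k[x_1,\ldots,x_{m-1}]$. Choose each ideal to contain the denominators found so far, and stop when these generate the unit ideal.
\item Glue the factorizations by Lemma~\ref{lem:cont} and Theorem~\ref{thm:glue}. The exponents required are determined by the denominators.
\item Repeat with $A(0)$, which involves one variable fewer.
\end{enumerate}
We make no claim about the number of factors produced.
\end{remark}

In the language of {\em Signal Processing}, Theorem~\ref{thm:main} says that every two-channel FIR filter bank with perfect reconstruction, in any number of dimensions, is a cascade of blocks $K$ followed by a scaling and a shift of one channel. Each block is invertible whatever filters are used as its parameters.

\section{The Group $SL_2(R)/P(R)$}

Theorem~\ref{thm:main} for $D=\Z$ gives a description of $P(R)$ that does not refer to any particular formula. By \cite{suslin}, $E_n(R)$ has the same description for $n\geq3$.

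\begin{cor}
For every ring $R$, the group $P(R)$ is the set of all values $\Phi(r_1,\ldots,r_m)$, where $m\geq0$, $\Phi\in SL_2(\Z[x_1,\ldots,x_m])$ and $r_i\in R$. The values of a fixed $\Phi$ are products of a bounded number of cubic Cohn matrices.
\end{cor}

For instance, if $\mathcal O$ is the ring of integers of a number field, then $SL_2(\mathcal O)$ is the set of values of a single $\Phi$ \cite{vaserstein,ln}. So $SL_2(\mathcal O)$ is boundedly generated by cubic Cohn matrices, even when it is not generated by elementary ones.

Call a regular Noetherian ring $R$ {\em unramified} if it contains a field, or if it is flat over $\Z$ and $R/pR$ is regular for every prime $p$. Polynomial rings over such a ring are again unramified. The proof of the next theorem follows Vorst's proof for $n\geq3$ \cite{vorst}.

\begin{thm}\label{thm:homotopy}
(Homotopy Invariance) If $R$ is an unramified regular ring, then
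$$SL_2(R[x_1,\ldots,x_m])=P(R[x_1,\ldots,x_m])\cdot SL_2(R).$$
\end{thm}
\pfbegin
It suffices to treat one variable $X$. The homomorphism $\Lambda\to R$ is regular, where $\Lambda$ is a prime field or $\Z$. By Popescu's theorem \cite{popescu}, $R$ is therefore a filtered colimit of smooth $\Lambda$-algebras. So we may assume that $R$ is a smooth $\Lambda$-algebra and a domain. By Theorem~\ref{thm:glue}, it is enough to prove
\begin{equation}\label{eq:goal}
SL_2(O[X])=P(O[X])
\end{equation}
for the localization $O$ of $R$ at any prime ideal. Since $O$ is local, we need only consider matrices $A$ with $A(0)=I$.

First note that (\ref{eq:goal}) holds for any local ring $O'$ that is a localization of $S=\Lambda[t_1,\ldots,t_d]$. Indeed, let $c\in S$ be a common denominator of the coefficients of $A$, invertible in $O'$. Then $A(cX)\in SL_2(S[X])=P(S[X])$ by Theorem~\ref{thm:main}, and we substitute $X/c$ for $X$.

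We now use induction on $\dim O$. If $\dim O\leq1$, then $O$ is a field or a discrete valuation ring, and Theorem~\ref{thm:main} applies. Let $\dim O\geq2$. We recall a construction of Lindel \cite{lindel} (see \cite{popescu2} for $\Lambda=\Z$).

Let $p\geq0$ be the characteristic of the residue field $\kappa$ of $O$, and let $\mathfrak n\neq0$ be the maximal ideal of the regular local ring $O/pO$. Lift a separating transcendence basis of $\kappa$ over its prime field to $t_1,\ldots,t_r\in O$. Over the subfield that this basis generates, $\kappa$ has a primitive element with separable minimal polynomial $\varphi$. Lift it to $t_{r+1}\in O$ so that $\varphi(t_{r+1})\in\mathfrak n\setminus\mathfrak n^2$. Complete $\varphi(t_{r+1})$ to a regular system of parameters of $O/pO$ by the images of $t_{r+2},\ldots,t_d\in O$.

Then $O$ is essentially \'etale over a localization $O'$ of $\Lambda[t_1,\ldots,t_d]$, with the same residue field. By the local structure of \'etale maps, $O$ is the localization of $O'[T]/(F)$ at $(\mathfrak m',T)$. Here $\mathfrak m'$ is the maximal ideal of $O'$, $h=F(0)\in\mathfrak m'$, and $F'(0)$ is a unit. It follows that $hO=TO$ and $O'/hO'\cong O/hO$.

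If $h=0$, then $O=O'$ and we are done. Otherwise the local rings of $O_h$ have smaller dimension than $O$. So $A\in P(O_h[X])$ by induction and Theorem~\ref{thm:glue}. Lemma~\ref{lem:patch} gives $A\in P(O[X])\,SL_2(O'[X])$, and (\ref{eq:goal}) is known for $O'$.
\pfend

\begin{cor}
Let $R$ be an unramified regular ring. A matrix $A\in SL_2(R)$ is a product of cubic Cohn matrices if and only if there is $H\in SL_2(R[X])$ with $H(0)=I$ and $H(1)=A$. If $R$ is smooth over a field, then
$$SL_2(R)/P(R)\;\cong\;[\,\mathrm{Spec}\,R,\ \mathbb{A}^2\setminus\{0\}\,]_{\mathbb{A}^1}.$$
\end{cor}
\pfbegin
If $A=W({\bf u})$, take $H=W(X{\bf u})$. Conversely, Theorem~\ref{thm:homotopy} and $H(0)=I$ give $H\in P(R[X])$, so $A\in P(R)$.

For $R$ smooth over a field, A.~Asok, M.~Hoyois and M.~Wendt \cite[Theorem 4.2.1]{ahw} show that $[\mathrm{Spec}\,R,SL_2]_{\mathbb{A}^1}$ is the quotient of $SL_2(R)$ by polynomial homotopy. The first row map $SL_2\to\mathbb{A}^2\setminus\{0\}$ is an $\mathbb{A}^1$-bundle, hence an $\mathbb{A}^1$-weak equivalence.
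\pfend

We end with a statement for arbitrary Noetherian rings, in contrast with the free quotients of \cite{km}. The argument is modeled on Bak's \cite{bak}.

\begin{thm}
If $R$ is Noetherian of finite Krull dimension $d$, then $SL_2(R)/P(R)$ is nilpotent of class at most $d$.
\end{thm}
\pfbegin
A matrix congruent to $I$ modulo the nilradical has an invertible entry. So the group for $R$ embeds in the group for $R_{\rm red}$, and we may assume that $R$ is reduced. Its total ring of fractions is then a finite product of fields, over which $SL_2=E_2$. This settles the case $d=0$.

Let $d>0$. Let $A\in SL_2(R)$, and let $B$ lie in the $d$-th term of the lower central series of $SL_2(R)$, the first term being the whole group. Choose a non-zero-divisor $h$ with $A\in E_2(R_h)$. For each $N\geq1$, the ring $R/h^NR$ is zero or has dimension less than $d$. By induction, the image of $B$ lies in $P(R/h^NR)$. Hence $B=B_0B_1$ with $B_0\in P(R)$ and $B_1\equiv I\pmod{h^N}$. For large $N$, Lemma~\ref{lem:cont}(1) shows that $A$ commutes with $B_1$ modulo $P(R)$. So $A$ commutes with $B$ modulo $P(R)$.
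\pfend

\end{document}
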